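\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\gfour}{\mathbf{g}}
\newcommand{\hfour}{\mathbf{h}}
\newcommand{\fin}[1]{\mathring{#1}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\step}{\vskip 3mm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Non-oscillatory vacuum singularities\\
arbitrarily close to Mixmaster spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
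\maketitle

\begin{abstract}
We show that the oscillatory singularity of the vacuum Bianchi IX, or Mixmaster,
spacetimes is not stable under smooth perturbations.
For a class of Mixmaster initial data of positive Lebesgue measure,
we construct vacuum data on $S^3$, arbitrarily close in $C^\infty$,
for which the oscillations stop on an open subset of space of measure arbitrarily close to full.
There the singularity is Kasner-like.
Kasner-like vacuum singularities without symmetry were previously constructed
by Klinger and by Fournodavlos and Luk, in a neighborhood of the singularity,
and inhomogeneous bounces were analyzed by Li in Gowdy symmetry.
We use the method that N\"utzi, Reiterer and Trubowitz applied
to the Einstein-scalar field system:
final data, a filtration, and crude estimates in the direction away from the singularity.
The new ingredient is that every bounce loses two spatial derivatives,
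and that this loss can be used to steer the solution.
The perturbations are special, so the result does not contradict
the conjecture of Belinskii, Khalatnikov and Lifshitz for Baire generic data.
\end{abstract}

\tableofcontents

\section{Introduction}

The vacuum equations $\Ric_{\gfour}=0$ admit the Bianchi IX or Mixmaster solutions
\begin{equation}\label{eq:ix}
\gfour=-(a_1a_2a_3)^2d\tau^2+\textstyle\sum_{i=1}^3a_i(\tau)^2\,\omega^i\otimes\omega^i .
\end{equation}
Here the $\omega^i$ are left-invariant one-forms on $S^3$ with
$d\omega^i=\omega^j\wedge\omega^l$ for cyclic $(i,j,l)$, and
\begin{equation}\label{eq:ode}
\begin{gathered}
a_i'=-p_ia_i,\qquad p_i'=\tfrac12\big(a_i^4-(a_j^2-a_l^2)^2\big),\\
\textstyle\bar p^{\,2}-\sum_i p_i^2=\tfrac12\sum_i a_i^4-\sum_{i<j}a_i^2a_j^2,
\end{gathered}
\end{equation}
where $\bar p=p_1+p_2+p_3$.
Towards the singularity these solutions pass through Kasner epochs separated by bounces
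\cite{misner,bkl70}.
Belinskii, Khalatnikov and Lifshitz (BKL) proposed that general vacuum singularities
do the same, independently at each point of space \cite{bkl70,bkl82}.

\step
Much is known about \eqref{eq:ode}.
Ringstr\"om \cite{ri} proved that all solutions other than Taub-NUT oscillate forever.
Solutions that follow a prescribed infinite sequence of bounces were constructed in
\cite{lhwg,be,rthom}, and B\'eguin and Dutilleul \cite{bd} showed that such solutions
fill a set of positive measure.

Without symmetry, the rigorous theory is about non-oscillatory singularities.
With a scalar field these can be constructed from data on the singularity \cite{ar,nrt},
and they are stable \cite{frs}; see \cite{fgr,fg} for recent results.
In vacuum they require that the Kasner one-form with negative exponent be integrable \cite{lk}.
Under this condition they were constructed by Klinger \cite{kl} in the analytic class and by
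Fournodavlos and Luk \cite{fl} in the smooth class, see also \cite{af}.
These constructions do not say from which Cauchy data such singularities can arise.
For inhomogeneous bounces there are formal power series for one bounce \cite{rtfil},
exact $U(1)$ symmetric solutions generated from \eqref{eq:ix} in \cite{bm},
Li's nonlinear analysis in Gowdy symmetry \cite{li},
and the linear instability of Kasner \cite{pe}.
It has remained open whether the oscillatory character of \eqref{eq:ix}
survives small perturbations without symmetry. A survey is \cite{risurvey}.

\step
We answer this question in the negative.
Subsection \ref{sub:conj} formulates the question,
Subsection \ref{sub:main} states the theorem,
and Subsection \ref{sub:heur} explains the mechanism and what is borrowed from \cite{nrt}.

\subsection{A stability conjecture}\label{sub:conj}

The system \eqref{eq:ode} is chaotic, so no particular sequence of bounces can be stable.
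What could be stable is that there are infinitely many.
In the BKL picture a bounce is missed only where a certain function of space vanishes.
For \eqref{eq:ix} these functions are nonzero constants.
In general one expects them to vanish on surfaces, known as spikes \cite{rw}.
In $\mathbb T^3$ Gowdy symmetry, spikes are indeed isolated
for an open and dense set of data \cite{rigowdy}.
This suggests the following statement, whose wording is ours.

\begin{conjecture}[Stability of Mixmaster, informal]\label{conj}
Typical Mixmaster data have a $C^\infty$ neighborhood, in the space of all vacuum data on $S^3$,
such that all developments oscillate forever at almost every point of space.
\end{conjecture}

A weaker version only asks that the fraction of space that oscillates forever
be bounded below on some neighborhood. Both versions are false.

\subsection{The main result}\label{sub:main}

We put the singularity in the future and assume $\bar p>0$ for $\tau\ge0$. Set
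\[
q_i=p_i/\bar p,\qquad \nu_i=a_i^2/\bar p,\qquad \Omega(\tau)=\textstyle\int_0^\tau\bar p .
\]
The singularity is at $\Omega=\infty$.
A Kasner triple is a $q\in\R^3$ with $\sum q_i=\sum q_i^2=1$.
Up to order it is $(-u,\,1+u,\,u+u^2)/(1+u+u^2)$ for a unique $u\in[1,\infty]$.

\begin{definition}[Irrational solution]\label{def:irr}
A Kasner triple is irrational if $u$ is an irrational number.
A solution \eqref{eq:ix} is irrational if, as $\Omega\to\infty$,
the curve $(q,\nu)$ has a limit point $(q_*,0)$ with $q_*$ an irrational Kasner triple.
\end{definition}

The solutions asymptotic to periodic chains of bounces in \cite{lhwg} are irrational.
By the ergodicity of the Gauss map, almost every chain accumulates at an irrational triple.
By \cite{bd}, the solutions that shadow a set of chains of positive measure have positive measure.
So the irrational solutions contain a set of positive Lebesgue measure.

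\begin{definition}[Kasner-like]\label{def:kl}
A vacuum metric $-N^2d\tau^2+g$ on $[\tau_0,\infty)\times\mathcal V$ is Kasner-like
if there are smooth functions $\fin p_i$ on $\mathcal V$, which at each point are
a positive multiple of a Kasner triple with distinct entries, such that:
\begin{itemize}
\item $g=\sum_ie^{-2\fin p_i\tau}\theta^i\otimes\theta^i$,
where the coframe $\theta^i$ converges to a coframe as $\tau\to\infty$.
\item $-\frac12g^{-1}\p_\tau g$ converges to the endomorphism
with eigenvalues $\fin p_i$ that is diagonal in the limiting coframe.
\item $e^{(\fin p_1+\fin p_2+\fin p_3)\tau}N$ and $N^4\Riem_{abcd}\Riem^{abcd}$
have positive limits.
\end{itemize}
Convergence is exponential, locally uniformly with all spatial derivatives.
\end{definition}

So there is a curvature singularity at finite proper time, and the last Kasner epoch never ends.

\begin{theorem}[Instability of the Mixmaster oscillations]\label{thm:main}
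Let $\gfour$ be an irrational solution \eqref{eq:ix}, and let $s\in\mathbb N$ and $\eps>0$.
There are smooth vacuum data on $S^3$, within $\eps$ in $C^s$ of the data of $\gfour$ at $\tau=0$,
a time $\tau_0$ with $\Omega(\tau_0)>1/\eps$,
and open sets $\mathcal U\subseteq\mathcal V\subseteq S^3$,
such that the maximal globally hyperbolic development $\tilde\gfour$ satisfies:
\begin{itemize}
\item[a)] Early times: It contains $[0,\tau_0]\times S^3$,
and there the components of $\tilde\gfour-\gfour$ in the orthonormal frame of \eqref{eq:ix}
are smaller than $\eps$.
\item[b)] Late times: The causal future of $\{\tau_0\}\times\mathcal U$ is isometric
to the causal future of $\{\tau_0\}\times\mathcal U$
in a Kasner-like spacetime $[\tau_0,\infty)\times\mathcal V$.
Every future inextendible causal curve in it reaches $\tau=\infty$.
\item[c)] Size: The normalized Haar measure of $\mathcal U$ is larger than $1-\eps$.
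\end{itemize}
\end{theorem}

\subsection{Heuristics and method}\label{sub:heur}

In an inhomogeneous Kasner epoch, $g\approx\sum a_i^2\theta^i\otimes\theta^i$.
If $a_1$ grows, then the epoch is ended by a bounce unless the function
$\lambda_1=\theta^1\wedge d\theta^1/(\omega^1\wedge\omega^2\wedge\omega^3)$ vanishes.
BKL \cite{bkl82} found that the bounce turns the Kasner axes,
$\theta^2\to\theta^2+\sigma\theta^1$,
where $\sigma$ contains the derivative of $1/\lambda_1$ in the third direction.
Since $\lambda_2$ contains the derivative of $\sigma$ in that direction,
short wavelength perturbations of \eqref{eq:ix} obey
\[
(\lambda_2-1)_{\text{after}}\;\approx\;\text{const}\cdot
\Big(\frac{\p}{\p x^3}\Big)^2(\lambda_1-1)_{\text{before}} .
\]
After $J$ bounces, the relevant $\lambda_i$ depends on $2J$ derivatives of the original one.
Hence on a ball of radius $1/k$, a perturbation of size $k^{-2J}$
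should be able to make it vanish identically, and then there is no further bounce.

To turn this into a proof we use three ideas from N\"utzi, Reiterer and Trubowitz \cite{nrt}.
\begin{itemize}
\item The unknowns are weighted according to the BKL filtration of \cite{rtfil,nrt}.
This makes the equations triangular to leading order (Sections \ref{sec:fil} and \ref{sec:bounce}).
\item The true solution is constructed from final data at the singularity
(Section \ref{sec:final}).
The forward evolution serves only to select these data.
\item Estimates in the direction away from the singularity lose a fixed exponential factor,
and this is overcome by smallness of arbitrarily high order.
Here the loss is $k^C$ with $C$ independent of $J$, and the gain is $k^{-2J}$.
So the number of bounces takes over the role of the truncation order in \cite{nrt}.
\end{itemize}
We do not need the graded Lie algebra language of \cite{nrt}.
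The local solutions are real analytic.
They are patched into smooth data on $S^3$ using Appendix \ref{app}.

\section{Preliminaries}\label{sec:prel}

\emph{Frames.}
Let $L_i$ be dual to $\omega^i$, and let $\mu=\omega^1\wedge\omega^2\wedge\omega^3$.
The divergence $\dv$ of a vector field refers to $\mu$.
Balls and norms on $S^3$ refer to the round metric $\sum\omega^i\otimes\omega^i$.
A prime is $\p_\tau$. A bar denotes the sum of three components.

\step
\emph{The large parameter.}
We use a real parameter $k\to\infty$, and statements are for sufficiently large $k$.
Implicit constants are independent of $k$, but may depend on all other fixed data.
Let $x$ be exponential coordinates at the identity of $S^3$, with $L_i=\p/\p x^i$ at $x=0$.
Set $y=kx$ and $\p_i=\p/\p y^i$.
For bounded complex $y$, the vector field $L_i-k\p_i$ has bounded holomorphic coefficients.

\step
\emph{Holomorphic functions.}
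For $1\le r\le2$, let $\|\cdot\|_r$ be the supremum norm
on holomorphic functions of $y\in\C^3$ with $|y|=\max|y^i|<r$.
Tensors are measured by their components in $L_i,\omega^i$.
Throughout, $1\le r'<r\le2$ are arbitrary but fixed.
Within a proof we shrink the radius without comment,
a number of times that does not depend on $k$.
All constructions preserve reality on real $y$.

We use two facts about a holomorphic map $T$, bounded by $A$,
on the ball of radius $R$ in a complex Banach space.
It has Lipschitz constant at most $2A/R$ on the ball of radius $R/2$.
If $T(0)=0$, then $\|T(X)\|\le A\|X\|/R$ by the Schwarz lemma.

\section{Two theorems for long time intervals}\label{sec:two}

This section collects two standard tools, with the dependence of constants that we need.

\subsection{A holomorphic system}

Let $I$ be an interval and $\tau_\flat$ one of its endpoints, possibly $+\infty$. Consider
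\begin{equation}\label{eq:ck}
V(\tau)=V_0(\tau)+\int_{\tau_\flat}^\tau G(\tau,t)\,
\Big(\textstyle\sum_iA^i(t,V)\p_iV+A^0(t,V)\Big)\,dt
\end{equation}
for a vector valued $V(\tau,y)$.
The given functions $V_0$, $G$, $A^i$, $A^0$ are continuous in time,
and holomorphic in $|y|<r$ and $|V|<1$.

\begin{theorem}[Cauchy-Kovalevskaya]\label{thm:ck}
There are $\eps_0,C>0$, depending only on $r-r'$ and the size of the system, such that if
$|A^i|,|A^0|\le\mathsf m(t)$ and $\sup|G|\cdot\int_I\mathsf m\le\eps_0$, then:
\begin{itemize}
\item[a)] If $|V_0|\le\eps_0$, the Picard iterates converge uniformly on $I\times\{|y|<r'\}$
to a solution with $|V|\le\frac12$. In particular it depends holomorphically on parameters.
\item[b)] If the integrand is linear in $V$, then every bounded solution on $I\times\{|y|<r\}$
satisfies $\sup_I\|V\|_{r'}\le C\sup_I\|V_0\|_r$.
\end{itemize}
\end{theorem}

\begin{proof}
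We follow Nagumo's method \cite{wa}. Normalize $\sup|G|=1$. Set $\varrho=(r-r')/4$ and
\[
d(\tau,y)=r'+2\varrho-|y|-\frac{\varrho}{\eps_0}\Big|\int_{\tau_\flat}^\tau\mathsf m\Big| .
\]
We work on the set $d>0$. Note that $d\ge\varrho$ if $|y|<r'$.
By Cauchy's estimate, $|v|\le d^{-a}$ implies $|\p v|\le2^{a+1}d^{-a-1}$.
By substitution,
$|\int_{\tau_\flat}^\tau\mathsf m\,d^{-a}dt|\le(\eps_0/\varrho)\int_{d(\tau,y)}^2x^{-a}dx$.

Let $\mathcal K$ be the set of $V$ with $|V|\le\frac12$ and $|\p V|\le d^{-1/2}$.
It is complete in the norm $\sup d|V|$.
For $V\in\mathcal K$ the integrand of \eqref{eq:ck} is $O(\mathsf m\,d^{-1/2})$,
so its $y$-derivative is $O(\mathsf m\,d^{-3/2})$.
The integral is therefore $O(\eps_0)$, with derivative $O(\eps_0d^{-1/2})$.
Hence $\mathcal K$ is invariant for small $\eps_0$.
If $d|V-\tilde V|\le\eta$, then the integrands differ by $O(\eta\,\mathsf m\,d^{-2})$
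and the integrals by $O(\eta\,\eps_0d^{-1})$.
So the map is a contraction, which gives a). The last estimate also gives b).
\end{proof}

The iterates do not depend on the radii.
So maps constructed with this theorem, for different radii, are restrictions of one another.

\subsection{Solving away from the singularity}

\begin{theorem}[Fixed exponential loss]\label{thm:back}
Let $\gfour$ be a solution \eqref{eq:ix} with $(q,\nu)$ bounded for $\tau\ge0$, and let $s\ge3$.
There is a $C>0$ such that the following holds for all $\tau_0$,
with $\Lambda=e^{C(1+\Omega(\tau_0))}$.
Smooth vacuum data at distance $\eta\le\Lambda^{-2}$ in $H^{s+1}\times H^s$
from the data of $\gfour$ at $\tau_0$ are induced by a smooth vacuum metric $\gfour+\hfour$
on $[0,\tau_0]\times S^3$.
The orthonormal components of $\hfour$ satisfy
\[
\mathcal E:=\|\hfour\|_{H^s}+\textstyle\sum_{a=0}^3\|E_a\hfour\|_{H^s}\le\Lambda\eta,
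\qquad\text{where}\quad E_0=\p_\Omega,\quad E_i=(\nu_j\nu_l)^{1/2}L_i .
\]
\end{theorem}

\begin{proof}
By \eqref{eq:ode}, with $r_i=\frac12(\nu_i^2-(\nu_j-\nu_l)^2)$ and $|q|^2=\sum q_i^2$,
\begin{equation}\label{eq:wh}
\p_\Omega q_i=r_i+(1-|q|^2)q_i,\qquad
\p_\Omega\log\nu_i=1-|q|^2-2q_i,\qquad
\p_\Omega\log\bar p=|q|^2-1 .
\end{equation}
So the logarithms of $\bar p$, $\nu_i$, $a_i$ are $O(1+\Omega)$.
The $E_a$ are the orthonormal frame of $\gfour$ divided by the mean curvature.
With the same normalization, the connection and curvature components of $\gfour$
are polynomials in $(q,\nu)$, and so are the structure functions of the $E_a$.

Impose the wave map gauge with target $\gfour$.
At $\tau_0$, leave lapse and shift unperturbed
and use their time derivatives to satisfy the gauge condition.
Then $\mathcal E(\tau_0)\le e^{O(1+\Omega(\tau_0))}\eta$. The reduced equations read
\[
m^{ab}(\hfour)E_aE_b\hfour=\mathcal F(q,\nu,\hfour,E\hfour),
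\]
where $m^{ab}(0)$ is the Minkowski matrix,
and $\mathcal F$ is smooth with $\mathcal F(q,\nu,0,0)=0$.
Commute with up to $s$ right-invariant vector fields.
They commute with the $E_a$ and annihilate $q,\nu$.
The $E_i$ are divergence free,
and they are combinations of right-invariant fields with coefficients bounded in every $C^m$.
Eliminate $E_0^2\hfour$ from the commutators using the equation.
The usual energy identity and the Moser inequalities then give,
for a norm equivalent to $\mathcal E$,
the bound $|\p_\Omega\mathcal E|\le C'\mathcal E$ as long as $\mathcal E$ is below a fixed constant.
Gr\"onwall's inequality and the continuation criterion give the solution.
The gauge condition propagates because the constraints hold.
\end{proof}

\section{The filtered form of the vacuum equations}\label{sec:fil}

\subsection{Harmonic time}

Consider $-N^2d\tau^2+g$, where the lapse is defined by $\mathrm{vol}_g=N\mu$.
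Set $\kappa=-\frac12g^{-1}g'$.
The spatial components of the spacetime Ricci tensor vanish if and only if
\begin{equation}\label{eq:evol}
\kappa'=W:=N^2\Ric_g-N\nabla^2N .
\end{equation}
The remaining equations are $H=0$ and $M=0$, where
\[
H=\tfrac12\big(N^2R_g+(\tr\kappa)^2-\tr\kappa^2\big),\qquad
M=N\big(\dv_g(\kappa/N)-d(\tr\kappa/N)\big).
\]
If \eqref{eq:evol} holds, then the Einstein tensor has energy density $H/N^2$,
momentum density $M/N$ and stress $(H/N^2)g$.
Since $N'=-N\tr\kappa$, the contracted Bianchi identity becomes
\begin{equation}\label{eq:prop}
H'=-\dv(N^2g^{-1}M),\qquad M'=-dH .
\end{equation}

\subsection{Weighted unknowns}

Fix any reference functions $a_i(\tau)>0$,
and set $p_i=-a_i'/a_i$ and $b_i=a_1a_2a_3/a_i$. Write
\begin{equation}\label{eq:rep}
g=\textstyle\sum_ia_i^2\,\theta^i\otimes\theta^i,\qquad
\kappa=\sum_iP_i\,D_i\otimes\theta^i+\sum_{i\ne j}a_j^2S_{ij}\,D_i\otimes\theta^j,
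\end{equation}
where $D_i$ is dual to $\theta^i$ and $S_{ij}=S_{ji}$.
In the orthonormal frame $e_i=D_i/a_i$, with coframe $\vartheta^i=a_i\theta^i$,
the off-diagonal components of $\kappa$ are $\kappa_{ij}=a_ia_jS_{ij}$.
Define $n$ by $\theta^1\wedge\theta^2\wedge\theta^3=n\mu$, so $N=a_1a_2a_3n$.
The identity $(\dv_g\kappa)(X)=\dv_g(\kappa X)-\frac12\tr(\kappa g^{-1}\Lie_Xg)$ gives
\begin{equation}\label{eq:M}
M(X)=\dv(\kappa X)-\textstyle\sum_i(\Lie_X\theta^i)(\kappa D_i)-X(\tr\kappa)+\tr\kappa\;X(\log n).
\end{equation}
Set
\[
f_i=nD_i,\qquad \lambda_i=\theta^i\wedge d\theta^i/\mu,\qquad
\chi_{ij}=n\,d\theta^j(D_i,D_j)\;\;(i\ne j),\qquad \chi_{ii}=D_in .
\]
The frame $f$ determines $\theta$, because $n^2=\mu(f_1,f_2,f_3)$.
Abbreviate $c=(\lambda,\chi)$ and $z=(f,c,P,S)$.
Multiplying $z$ by the weights in Table \ref{tab:w} gives the unweighted unknown $U$.

\begin{table}[h]
\centering
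\renewcommand{\arraystretch}{1.25}
\begin{tabular}{r|cccccc}
weighted, $z$ & $P_i$ & $S_{ij}$ & $f_i$ & $\lambda_i$ & $\chi_{ij}$ & $\chi_{ii}$\\
\hline
weight & $1$ & $a_ia_j$ & $b_i$ & $a_i^2$ & $b_i$ & $b_i$\\
unweighted, $U$ & $\kappa_{ii}$ & $\kappa_{ij}$ & $F_i=Ne_i$ & $N\,d\vartheta^i(e_j,e_l)$
& $N\,d\vartheta^j(e_i,e_j)$ & $e_iN$
\end{tabular}
\caption{These are the weights of the BKL filtration in \cite{rtfil,nrt},
with the functions $a_i(\tau)$ in place of formal parameters.}\label{tab:w}
\end{table}

We fix the rotation of the frame using a constant $\gamma\ge0$.
Require $(\vartheta^i)'=-\sum_j(\kappa_{ij}+w_{ij})\vartheta^j$
with the antisymmetric matrix $w_{ij}=-\gamma(p_i-p_j)\kappa_{ij}$.
With $\pi_i=P_i-p_i$, this is
\begin{equation}\label{eq:theta}
(\theta^i)'=-\pi_i\theta^i-\textstyle\sum_{j\ne i}a_j^2\big(1-\gamma(p_i-p_j)\big)S_{ij}\theta^j .
\end{equation}
Below, $\langle S\rangle$ stands for a linear combination of derivatives $f_m(S)$ and products $cS$.
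The letter $Q$ stands for a linear combination of derivatives $f_m(c)$, products $cc$
and, if $\gamma\neq0$, products $SS$.
The coefficients are polynomials in the $\gamma p_i$.

\begin{lemma}[Filtered equations]\label{lem:sys}
Equations \eqref{eq:evol} and \eqref{eq:theta} imply
\begin{subequations}\label{eq:sys}
\begin{align}
f_i'&=(\pi_i-\bar\pi)f_i+\textstyle\sum_{j\ne i}a_i^2\big(1-\gamma(p_j-p_i)\big)S_{ij}f_j,
\label{eq:f}\\
\lambda_i'&=-2\pi_i\lambda_i+\textstyle\sum_{j\ne i}a_j^2\langle S_{ij}\rangle,
\label{eq:lam}\\
\chi_{ij}'&=(\pi_i-\bar\pi)\chi_{ij}-f_i(P_j)+\textstyle\sum_{l\ne m}a_m^2\langle S_{lm}\rangle,
\label{eq:chi}\\
P_i'&=\tfrac12(a_i^4\lambda_i^2-a_j^4\lambda_j^2-a_l^4\lambda_l^2)+\textstyle\sum_mb_m^2Q,
\label{eq:P}\\
S_{ij}'&=\big(p_i+p_j-\gamma(p_i-p_j)(P_i-P_j)\big)S_{ij}+\textstyle\sum_ma_m^2Q,
\label{eq:S}
\end{align}
\end{subequations}
where $P_j$ is replaced by $\bar P$ in \eqref{eq:chi} if $i=j$.
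The $Q$ that multiplies $a_1^2$ in \eqref{eq:S} is
\begin{equation}\label{eq:key}
\tfrac12f_3(\lambda_1)+\lambda_1\chi_{31}\quad\text{for $S_{12}$},\qquad
-\tfrac12f_2(\lambda_1)-\lambda_1\chi_{21}\quad\text{for $S_{13}$}.
\end{equation}
In unweighted form, $U'$ is a linear combination of products $UU$ and derivatives $F_m(U)$,
and $F$ occurs as an algebraic factor only in its own equation.
Conversely, a solution of \eqref{eq:sys} gives a solution of \eqref{eq:evol}
if at one time $c$ equals the value $c(f)$ computed from $f$.
\end{lemma}

\begin{proof}
The first three equations follow by differentiating the definitions,
using \eqref{eq:theta} and $n'=-\bar\pi n$.
The matrix $(\kappa_{ij})$ satisfies $\kappa'=W+[\kappa,w]$,
and the commutator gives the terms with $\gamma$.

By the Koszul formula, $W_{ij}$ is a sum of products of two entries
from the last four columns of Table \ref{tab:w}, where $F_m$ acts as a derivative.
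Under $e_m\to\varepsilon_me_m$ with signs $\varepsilon_m$,
the component $W_{ij}$ is multiplied by $\varepsilon_i\varepsilon_j$,
the entries of weight $b_m$ by $\varepsilon_m$,
and the entries of weight $a_m^2$ by $\varepsilon_1\varepsilon_2\varepsilon_3$.
So the products in $W_{ii}$ have weights $a_m^4$ or $b_m^2$.
Those in $W_{12}$ have weights $b_1b_2$ or $b_3a_m^2$, which are all of the form $a_1a_2a_m^2$.
The terms of weight $a_m^4$ are the same as in \eqref{eq:ode}.
The terms of weight $b_3a_1^2$ in $W_{12}$ are those that contain $v=d\vartheta^1(e_2,e_3)$,
namely
\[
\Ric_g(e_1,e_2)=\tfrac12e_3(v)+v\,d\vartheta^1(e_3,e_1)+\ldots,\qquad
\nabla^2N(e_1,e_2)=-\tfrac12v\,e_3(N)+\ldots
\]
This gives the first formula in \eqref{eq:key}. Exchanging $e_2$ and $e_3$ gives the second.
For the converse, \eqref{eq:f} is equivalent to \eqref{eq:theta}.
So $c$ and $c(f)$ both solve \eqref{eq:lam}, \eqref{eq:chi},
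which for given $f,P,S$ are linear ordinary differential equations.
\end{proof}

\subsection{States}

\begin{definition}[State]
A state at time $\tau$ is a tuple $X=(\varphi_{ij},\pi_i)$ of twelve functions of $y$.
It represents the data \eqref{eq:rep} with
$\theta^i=\omega^i+\sum_j\varphi_{ij}\omega^j$ and $P_i=p_i+\pi_i$ and $S=0$.
No constraints are imposed.
For cyclic $(i,j,l)$ set $\ell_i(X)=\p_j\varphi_{il}-\p_l\varphi_{ij}$.
\end{definition}

For small states, the definition of $\lambda_i$ gives
\begin{equation}\label{eq:ell}
\lambda_i=1+k\,\ell_i(X)+O(\|X\|_r+k\|X\|_r^2).
\end{equation}

\begin{lemma}[Diagonalization]\label{lem:diag}
Suppose that in \eqref{eq:rep} the $P_i$ are separated, $\theta-\omega$ is small,
and $\eta=\max_{i\neq j}|a_j^2S_{ij}|$ is small.
Then $(g,\kappa)$ is represented by a unique small state.
It depends holomorphically on $(\theta,P,S)$ and differs from $(\theta,P)$ by $O(\eta)$,
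uniformly in the $a_i$.
\end{lemma}

\begin{proof}
By \eqref{eq:rep}, $\kappa$ has eigenvalues $P_i+O(\eta)$
and eigenvectors $\tilde D_i=D_i+O(\eta)$, with dual coframe $\tilde\theta^i=\theta^i+O(\eta)$.
The eigenvectors are orthogonal,
so $g(\tilde D_i,-)=g(\tilde D_i,\tilde D_i)\tilde\theta^i$.
Evaluating on $D_i$ gives $g(\tilde D_i,\tilde D_i)=a_i^2(1+O(\eta))$. Now normalize.
\end{proof}

\section{Homogeneous solutions, sharp bounces}\label{sec:hom}

From now on $\gfour$ is a fixed irrational solution, called the background.
Rescaling by $\varsigma>0$ means
$(a_i,p_i,\tau)\to(\varsigma a_i,\varsigma^2p_i,\tau/\varsigma^2)$.
It multiplies $\gfour$ by $\varsigma^2$ and preserves $q,\nu,\Omega$. Set
\[
\delta=k^{-100}.
\]

\begin{lemma}[Strings of sharp bounces]\label{lem:bg}
The curve $(q,\nu)$ is bounded for $\tau\ge0$.
There are a constant $B$, indices $i_1,i_2,\ldots$ with $i_m\ne i_{m+1}$,
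and positive multiples $p^{(0)},p^{(1)},\ldots$ of irrational Kasner triples, with
\[
p^{(m)}_{i_m}=-p^{(m-1)}_{i_m}>0,
\]
such that the following holds for every $J\ge1$.
Along a sequence $k\to\infty$, after rescaling by a factor in $[k^{-B},k^B]$,
there are times $\tau_0<\ldots<\tau_J$ with:
\begin{enumerate}[({a}1),leftmargin=12mm]
\item\label{a1} $\Omega(\tau_0)\to\infty$, $\Omega(\tau_0)\le B\log k$, and $a_i(\tau_0)\ge k^{-B}$.
\item\label{a2} $\tau_J-\tau_0=O(\log k)$, and $a_i,p_i$ are bounded on $[\tau_0,\tau_J]$.
\item\label{a3} $a_i(\tau_m)^2\le\delta$ for all $i$, and $p(\tau_m)\to p^{(m)}$.
\item\label{a4} On $I_m=[\tau_{m-1},\tau_m]$ we have $a_i^2\le\delta$ for $i\ne i_m$,
and $\int_{I_m}a_{i_m}^2=O(1)$.
Outside a subinterval of bounded length, the $p_i$ are uniformly separated.
\end{enumerate}
\end{lemma}

It is essential that $B$ does not depend on $J$.

\begin{proof}
An irrational triple has distinct entries, so $\gfour$ is not Taub-NUT.
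Ringstr\"om's attractor theorem \cite{ri} then says that $\sum_{i<j}\nu_i\nu_j\to0$.
The constraint in \eqref{eq:ode} reads $|q|^2+\frac12\sum\nu_i^2=1+\sum_{i<j}\nu_i\nu_j$,
so $(q,\nu)$ is bounded. By \eqref{eq:wh},
\[
\p_\Omega\log(\nu_1\nu_2\nu_3)=-3\textstyle\sum_i(q_i-\frac13)^2 .
\]
No solution of \eqref{eq:wh}, even one with some $\nu_i=0$,
has $q=(\frac13,\frac13,\frac13)$ on an interval.
Indeed this would force all $r_i=-\frac29$,
whereas $8r_1r_2r_3=\prod(\nu_i+\nu_j-\nu_l)^2\ge0$.
By compactness, the right hand side has integral below a negative constant
over every unit interval. Hence $\nu_1\nu_2\nu_3$ decays exponentially in $\Omega$.

Choose times $t_0$ with $\Omega_0=\Omega(t_0)\to\infty$ and $(q,\nu)(t_0)\to(q_*,0)$.
Rescale so that $\bar p(t_0)=1$. By \eqref{eq:wh}, the factor is $e^{O(\Omega_0)}$.
Then at $t_0$ we have $(p,a)\to(q_*,0)$, all $\log a_i$ are $O(\Omega_0)$,
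and $\min a_i\le e^{-c_1\Omega_0}$ for some $c_1>0$.

Next we recall why the solution follows a chain of bounces.
Near an equilibrium $(p,0)$ of \eqref{eq:ode} with $p_1<0<p_2,p_3$,
the function $a_1$ grows and $a_2,a_3$ decay exponentially. The quantities
\begin{equation}\label{eq:cons}
p_1+p_2,\qquad p_1+p_3,\qquad p_1^2+\tfrac14a_1^4
\end{equation}
have derivatives $O(a_2^2+a_3^2)$.
So a solution that starts $o(1)$-close to the equilibrium leaves a fixed neighborhood
$o(1)$-close to the orbit on which $a_2=a_3=0$ and \eqref{eq:cons} are constant.
By continuous dependence, it then comes $o(1)$-close to the endpoint
$(-p_1,\,p_2+2p_1,\,p_3+2p_1)$ of that orbit.
This is the Kasner map, which sends $u$ to $u-1$ if $u>2$, and to $1/(u-1)$ if $u<2$.
It preserves irrationality.

Thus for every fixed $m$, the solution stays $o(1)$-close to the first $m$ orbits
of the chain that starts at $q_*$.
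Let $t_1<t_2<\ldots$ be the bounce times, at which the respective $a_i$ is maximal.
On each finite part of the chain, all $p_i+p_j$ are bounded below by a positive constant.
So the products $a_ia_j$ decrease exponentially.
Moreover $t_{m+1}-t_m=O(1+\max_i|\log a_i(t_m)|)$, so $t_m-t_0=O(\Omega_0)$ by induction.

Two directions alternate only until $u<2$.
So there is an $m_0$, depending only on $q_*$, such that all three directions have bounced
by the time $t_{m_0}$.
The smallest $a_i$ has then grown to size one, so $t_{m_0}-t_0\ge c_2\Omega_0$. Hence
\[
a_ia_j\le e^{-c_3\Omega_0}\qquad\text{for $i\ne j$ on $[t_{m_0},t_{m_0+J+1}]$},
\]
with $c_2,c_3>0$ independent of $J$. Define $k$ by $\delta=e^{-c_3\Omega_0}$.

On this interval the three open sets $\{a_i^2>\delta\}$ are disjoint.
An interior maximum of $a_i$ has $p_i=0$, which happens only during a bounce.
If $a_i^2>\delta$ there, it must be a bounce in direction $i$.
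So the union of the three sets consists of disjoint intervals, one around each bounce.
Let $\tau_m$ be a point between the intervals around $t_{m_0+m}$ and $t_{m_0+m+1}$.
Then \ref{a2}, \ref{a3}, \ref{a4} follow from the above description.
Since $\tau_0<t_{m_0+1}$, we get \ref{a1} with $B$ independent of $J$.
\end{proof}

In Sections \ref{sec:bounce} and \ref{sec:final} and Subsection \ref{sub:local},
$J$ is fixed and $k$ runs through this sequence.
On $[\tau_0,\tau_J]$, the reference functions $a_i$ are those of the rescaled background.

\section{One bounce, loss of two derivatives}\label{sec:bounce}

Using \ref{a4}, fix $\gamma$ so large that on every $I_m$,
outside a subinterval of bounded length,
\begin{equation}\label{eq:damp}
p_i+p_j-\gamma(p_i-p_j)^2\le0\qquad(i\ne j).
\end{equation}

\begin{theorem}[The bounce map]\label{thm:bounce}
Let $1\le m\le J$. Every state $X$ at $\tau_{m-1}$ with $\|X\|_r<k^{-5/2}$ evolves into
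a solution of \eqref{eq:evol} on $I_m\times\{|y|<r'\}$, holomorphic in $y$.
Its $U$ is $o(1)$-close to that of the background, and $F_i=O(k^{-50})$.
Its state $T_m(X)$ at $\tau_m$ is holomorphic in $X$, and
\begin{equation}\label{eq:T}
\|T_m(X)-k^2T^0_mX\|_{r'}=O(k^{5/4}\|X\|_r).
\end{equation}
Here $T^0_m$ is a second order differential operator in $y$ with bounded constant coefficients, and
\begin{equation}\label{eq:two}
\ell_{i_{m+1}}(T^0_mX)=\beta^{(m)}\,\p_l^2\,\ell_{i_m}(X),
\end{equation}
where $l$ is the index different from $i_m,i_{m+1}$,
and the number $\beta^{(m)}$ has a nonzero limit as $k\to\infty$.
\end{theorem}

\begin{proof}
After a cyclic permutation, $i_m=1$.
Superscripts $-$ and $+$ denote values at $\tau_{m-1}$ and $\tau_m$.
Initially $\pi^-=O(k^{-5/2})$, while $\lambda_i^--1$ and $\chi_{ij}^-$ are $O(k^{-3/2})$.

\emph{Step 1: Propagators.}
Consider a linear ordinary differential equation on $I_m$ with matrix
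\begin{equation}\label{eq:mat}
\mathcal D+\mathcal N+O(a_1^2+k^{-1/4}).
\end{equation}
Here $\mathcal D$ is diagonal, each entry being zero or the left hand side of \eqref{eq:damp},
and $\mathcal N$ is constant with at most one nonzero entry, which is off the diagonal.
If $\mathcal N=0$, the forward propagator is $O(1)$ by \ref{a2}, \ref{a4} and Gr\"onwall.
In general it is $O(k^{1/10})$.
To see this, multiply one unknown by a constant,
chosen so that afterwards $|\mathcal N|\,|I_m|\le\frac1{10}\log k$.

\emph{Step 2: The truncated system.}
Delete from \eqref{eq:theta} and \eqref{eq:sys} all terms with a factor $a_2^2$ or $a_3^2$.
In Steps 2 and 3, all unknowns refer to the solution $z^0$ of this truncated system with data $X$.
The equations
\[
P_1'=-P_2'=-P_3'=\tfrac12a_1^4\lambda_1^2,\qquad\lambda_1'=-2\pi_1\lambda_1
\]
form a closed system. The background $(P,\lambda_1)=(p,1)$ solves it up to $O(\delta)$,
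and the linearization has the form \eqref{eq:mat}.
By a continuity argument, $\pi$ and $\lambda_1-1$ are $O(k^{-7/5})$.
Hence $h_i=\exp(-\int_{\tau_{m-1}}^\tau\pi_i)=1+O(k^{-5/4})$.
The truncation of \eqref{eq:theta} is solved by
\begin{equation}\label{eq:shear}
\theta^1=h_1\theta^{1-},\qquad\theta^j=h_j(\theta^{j-}+\sigma_j\theta^{1-})\quad(j=2,3),
\end{equation}
where $\sigma_j^-=0$ and
\[
\sigma_j'=-\big(1-\gamma(p_j-p_1)\big)\Sigma_j,\qquad\Sigma_j=a_1^2(h_1/h_j)S_{1j}.
\]
From \eqref{eq:shear} we get
\begin{equation}\label{eq:subst}
\lambda_1=h_1^2\lambda_1^-,\qquad f_3=h_1h_2f_3^-,\qquad
\chi_{31}=h_1h_2\big(f_3^-(\log h_1)+\chi_{31}^-+\sigma_2\lambda_1^-\big).
\end{equation}
By \eqref{eq:key}, the pair $(\sigma_2,S_{12})$ therefore solves a linear system \eqref{eq:mat}
with $\mathcal N=0$, zero data, and source $O(k^{-1/4}a_1^2)$.
So it is $O(k^{-1/4})$. The same holds for $(\sigma_3,S_{13})$.
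Hence $\theta-\omega=O(k^{-1/4})$ and $c=O(k^{3/4})$.
Finally \eqref{eq:S} gives $S_{23}=O(k^{7/4})$. In particular $z^0=O(k^2)$.

\emph{Step 3: Rotation of the axes.}
Set $Z=\Sigma_2+(P_2-P_1)\sigma_2$. By \eqref{eq:S}, \eqref{eq:key} and \eqref{eq:subst},
\[
\Sigma_2'=-(P_2-P_1)\sigma_2'
+a_1^4\Big(\tfrac12f_3^-(h_1^4\lambda_1^-)+h_1^4\lambda_1^-\chi_{31}^-+\lambda_1^2\sigma_2\Big).
\]
We have $(P_2-P_1)'=-a_1^4\lambda_1^2$ and $a_1^4h_1^4\lambda_1^-=2P_1'/\lambda_1^-$.
So $Z'=(f_3^-+2\chi_{31}^-)(P_1'/\lambda_1^-)$, and
\begin{equation}\label{eq:bkl}
Z^+=(f_3^-+2\chi_{31}^-)\,\frac{P_1^+-P_1^-}{\lambda_1^-}.
\end{equation}
This is the formula of \cite{bkl82} for the rotation of the Kasner axes.

The truncated system conserves $P_1^2+\frac14a_1^4\lambda_1^2$,
and the background conserves \eqref{eq:cons} up to $O(\delta\log k)$.
With \ref{a3} this gives $P_1^+=p_1^++O(k^{-5/2})$. Also $\Sigma_2^+=O(\delta)$.
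Insert \eqref{eq:ell} into \eqref{eq:bkl}, and argue in the same way for $\sigma_3$.
With $\beta_j=(p_1^+-p_1^-)/(p_j^+-p_1^+)$, the result is
\[
\sigma_2^+=-\beta_2k^2\p_3\ell_1(X)+O(k^{-3/2}),\qquad
\sigma_3^+=\beta_3k^2\p_2\ell_1(X)+O(k^{-3/2}).
\]
The $\beta_j$ have finite nonzero limits by Lemma \ref{lem:bg}.
Let $T_m^0X$ be the state with
$\varphi_{21}=-\beta_2\p_3\ell_1(X)$ and $\varphi_{31}=\beta_3\p_2\ell_1(X)$,
and all other components zero. Then
\[
\ell_2(T^0_mX)=-\beta_2\p_3^2\ell_1(X),\qquad\ell_3(T^0_mX)=-\beta_3\p_2^2\ell_1(X),
\]
which is \eqref{eq:two}.
By \eqref{eq:shear}, the pair $(\theta-\omega,\pi)$ at $\tau_m$ equals $k^2T_m^0X+O(k^{-5/4})$.

\emph{Step 4: The full system.}
Define the degree of a component of $z$ to be the total power of $a_2,a_3$ in its weight,
as in \cite{rtfil}. It is $0$, $1$ or $2$.
The components of degree zero are $P$ and $\lambda_1$.
Since the unweighted system is quadratic, a term survives the truncation exactly when
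the degrees of its two factors add up to the degree of the left hand side.

Linearize the truncated system at $z^0$.
The equation for a component then involves only components of the same or lower degree.
Since every $f_i$ has positive degree, derivatives fall only on components of lower degree.
The terms of lower degree, written with $\p_i$, have coefficients $O(k^3)$.
The terms of the same degree have coefficients made from $P,\lambda_1$ and their $L$-derivatives,
and these derivatives are $O(k^{-1/4})$.
Inspecting \eqref{eq:sys}, these terms form a matrix \eqref{eq:mat},
where $\mathcal N$ comes from $-2\pi_1\lambda_1$.
Let $G=O(k^{1/10})$ be its propagator.

For components of degree $e$, write $z=z^0+k^{-50+10e}V$.
Then \eqref{eq:sys} becomes \eqref{eq:ck} with $V_0=0$.
The linear terms of lower degree contribute $O(k^{3-10})$ to $\mathsf m$.
The quadratic terms contribute $O(k^{1-60+50})$.
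The deleted terms contribute $O(\delta k^{4+50})$.
So $\sup|G|\int\mathsf m\to0$, and Theorem \ref{thm:ck} gives a solution $z=z^0+O(k^{-30})$.
The claims about $U$ and $F_i$ follow, since all weights of positive degree are $O(k^{-50})$.

At $\tau_m$ we have $a_j^2S_{ij}=O(\delta k^2)$, so Lemma \ref{lem:diag} defines $T_m(X)$.
The holomorphic map $T_m-k^2T_m^0$ is $O(k^{-5/4})$ on the ball of radius $k^{-5/2}$.
It vanishes at $X=0$, where by uniqueness the solution is the background.
The Schwarz lemma gives \eqref{eq:T}.
\end{proof}

\begin{lemma}[Going back through a bounce]\label{lem:rev}
There is a $C$, depending on $J$, such that the following holds in Theorem \ref{thm:bounce}.
A state at distance $\eta\le k^{-2C}$ from $T_m(X)$ is the state at $\tau_m$
of a solution of \eqref{eq:evol} on $I_m$, on a slightly smaller polydisc.
It has $F_i=O(k^{-50})$, and its state at $\tau_{m-1}$ is $X+O(k^C\eta)$.
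\end{lemma}

\begin{proof}
By \ref{a1} and \ref{a2}, all weights are bounded below by a power of $k$.
So passing between states and $U$ costs a power of $k$.
Apply to the new state the frame rotation that undoes the diagonalization of $T_m(X)$.
Let $v$ be the difference of the two unknowns $U$, with the $F$-components multiplied by $k^2$.
At $\tau_m$ it is $O(k^{C_1}\eta)$.

The known solution has $U=O(1)$, $L_iU=O(k)$ and $F_i=O(k^{-50})$.
So in the equation for $v$, the linear terms without derivatives
have a matrix bounded by a constant $C_2$,
and the linear terms with $\p_iv$ have coefficients $O(k^{-49})$.
Write $v=k^{C_1+1}\eta\,e^{C_2(\tau_m-\tau)}V$.
By \ref{a2}, the exponential is bounded by a power of $k$.
For large $C$ we get \eqref{eq:ck} with $\tau_\flat=\tau_m$, $|G|\le1$, $V_0=O(1/k)$
and $\mathsf m=O(1/k)$.
Apply Theorem \ref{thm:ck}, and then Lemma \ref{lem:diag} at $\tau_{m-1}$.
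\end{proof}

\section{Final data, Kasner-like solutions}\label{sec:final}

Here $t=\tau-\tau_J\ge0$ and $\gamma=0$.
The reference functions are $a_i=a_i(\tau_J)e^{-p_it}$, with the constants $p_i=p_i(\tau_J)$.
After a cyclic permutation, $i_{J+1}=1$.
With $p_\flat=\min(p_2,p_3)$ we have $p_1<0<p_1+p_\flat$, uniformly in $k$. Set
\[
\alpha_+=\delta e^{-2p_1t},\qquad\alpha_-=\delta e^{-2p_\flat t},\qquad
\rho=(\alpha_+\alpha_-)^{1/20}=k^{-10}e^{-\zeta t},\qquad\zeta=\tfrac1{10}(p_1+p_\flat).
\]
By \ref{a3} we have $a_1^2\le\alpha_+$ and $a_2^2,a_3^2\le\alpha_-$. Hence $b_i^2\le\rho^{20}$.

Final data are a state $\fin X$ at $\tau_J$,
with coframe $\fin\theta^i$, frame $\fin D_i$ and exponents $\fin p_i=p_i+\fin\pi_i$.
The asymptotic constraints are $\fin H=0$ and $\fin M=0$,
where $\fin H=\sum_{i<j}\fin p_i\fin p_j$, and $\fin M$ is \eqref{eq:M} evaluated on $\fin X$.
The next theorem is a quantitative version of the known constructions \cite{kl,fl}.
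It is important that $\Psi$ is defined for all final data, not only the admissible ones.

\begin{theorem}[From final data to Cauchy data]\label{thm:final}
Fix $A>0$. On the ball $\|\fin X\|_r<A/k$ there is a holomorphic map $\Psi$ with
$\|\Psi(\fin X)-\fin X\|_{r'}=O(k^{-100})$ such that:
\begin{itemize}
\item[a)] If $\fin\theta^1\wedge d\fin\theta^1=0$, then $\Psi(\fin X)$ is the state at $t=0$
of a solution of \eqref{eq:evol} on $\{t\ge0,\,|y|<r'\}$, and
\begin{equation}\label{eq:asy}
F_i=O(\rho^9),\qquad H=\fin H+O(\rho^{10}),\qquad M=\fin M-t\,d\fin H+O(\rho^{10}).
\end{equation}
\item[b)] If in addition $\fin X$ is real and $\fin H=0$, $\fin M=0$,
then this solution is vacuum and Kasner-like.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\fin f(t),\fin c(t)$ be computed from the coframe $e^{-\fin\pi_it}\fin\theta^i$.
They solve \eqref{eq:f}--\eqref{eq:chi} with $P=\fin p$ and $S=0$.
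Since $\fin X=O(1/k)$, they are $O((1+t)e^{O(t/k)})$.
So any product of at most two of them, times the factor $k$ from one derivative $L_i$,
is $O(\rho^{-1})$.

We solve \eqref{eq:sys} with $c$ as an independent unknown.
Write each quantity in the first column below as the second column times a component of $V$.
Note that $\lambda_1$ is compared with zero, not with $\fin\lambda_1$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|l|l|l}
\text{unknown}&\text{size}&\text{rate, up to }O(1/k)&\text{remainder}\\
\hline
S_{1j}\;\;(j=2,3)&\alpha_-\rho^{-2}&p_1+p_j+2p_\flat-2\zeta&\alpha_-\rho^{-1}\\
S_{23}&\alpha_+\rho^{-2}&2p_1+p_2+p_3-2\zeta&\alpha_+\rho^{-1}\\
\lambda_1&\alpha_-^2\rho^{-4}&4p_\flat-4\zeta&\alpha_-^2\rho^{-3}\\
P-\fin p&\rho^{18}&18\zeta&\rho^{19}\\
f-\fin f&\rho^{16}&16\zeta&\rho^{17}\\
c-\fin c\;\;(c\ne\lambda_1)&\rho^{14}&14\zeta&\rho^{15}
\end{array}
\]
Each equation takes the form $V'=\text{rate}\cdot V+\text{remainder}/\text{size}$.
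The rate is independent of $t$.
It comes from the derivative of the size and from the diagonal term of \eqref{eq:sys} at $P=\fin p$.
The remainder is affine in $\p V$, and the last column bounds its coefficients for $|V|<1$.
We check the rows in turn.
\begin{itemize}
\item For $S_{1j}$, the terms with $a_2^2,a_3^2$ are $O(\alpha_-\rho^{-1})$.
By \eqref{eq:key}, the term with $a_1^2$ is $O(\alpha_+\alpha_-^2\rho^{-5})=O(\alpha_-\rho^{15})$.
For $S_{23}$ use $a_m^2\le\alpha_+$.
\item For $\lambda_1$, equation \eqref{eq:lam} involves only
$a_j^2S_{1j}=O(\alpha_-^2\rho^{-2})$ with $j=2,3$, and $(P_1-\fin p_1)\lambda_1$.
\item For $P$, we have $a_2^4,a_3^4,b_m^2\le\rho^{20}$ and $a_1^4\lambda_1^2=O(\rho^{32})$.
\item For $f$ and $c$, we have $a_j^2S_{ij}=O(\rho^{18})$ for all $i\ne j$,
and $P-\fin p=O(\rho^{18})$.
The only other term is $(f_i-\fin f_i)(\fin p)=O(\rho^{15})$ in \eqref{eq:chi}.
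\end{itemize}
All rates have positive real part.
So integrating from $\tau_\flat=\infty$ gives \eqref{eq:ck}
with $V_0=0$, $|G|\le1$ and $\mathsf m=O(\rho)$, and Theorem \ref{thm:ck} applies.
Define $\Psi(\fin X)$ by applying Lemma \ref{lem:diag} to $(f,P,S)$ at $t=0$.
The estimate for $\Psi$ follows from the table.

a) Now $\fin\lambda_1=0$, so $c-c(f)=O(\rho^{10})$.
This difference solves a linear homogeneous ordinary differential equation
with coefficients $O(1/k)$, so it is zero.
By Lemma \ref{lem:sys} we have a solution of \eqref{eq:evol}.
The bound for $F_i=b_if_i$ is immediate.
The terms in $N^2R_g$ have the same form as those in \eqref{eq:P}, which gives the claim for $H$.
By \eqref{eq:rep} and \eqref{eq:M}, the form $M$ is within $O(\rho^{10})$
of its value for $S=0$, $P=\fin p$ and the coframe $e^{-\fin\pi_it}\fin\theta^i$.
If $S=0$, then by \eqref{eq:M},
\begin{equation}\label{eq:scale}
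\text{replacing $\theta^i$ by $e^{\phi}\theta^i$, for one $i$, adds $(\bar P-P_i)\,d\phi$ to $M$.}
\end{equation}
So that value is $\fin M-t\,d\fin H$.

b) By \eqref{eq:asy}, $V=(\rho^{-2}H,\rho^{-1}M)$ tends to zero.
Note that $N^2g^{-1}=\sum F_i\otimes F_i$.
By \eqref{eq:prop}, $V$ solves a linear equation \eqref{eq:ck}
with $\tau_\flat=\infty$, $V_0=0$, $|G|\le1$ and $\mathsf m=O(k\rho)$.
So $V=0$ and the metric is vacuum.
The table shows that $e^{\fin\pi_it}\theta^i\to\fin\theta^i$
and $\kappa\to\sum\fin p_i\fin D_i\otimes\fin\theta^i$,
and that all components of $U$ other than $P$ tend to zero.
The convergence is exponential, with all derivatives by Cauchy's estimate.
By the Gauss and Codazzi equations,
$N^4\Riem_{abcd}\Riem^{abcd}\to8\sum_i\fin p_i^2(\fin p_j+\fin p_l)^2>0$.
\end{proof}

\section{Many bounces, true solutions}\label{sec:true}

\subsection{Local solutions}\label{sub:local}

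\begin{theorem}[Stopping after $J$ bounces]\label{thm:local}
Fix $J\ge1$. For large $k$ as in Lemma \ref{lem:bg},
there is a Kasner-like vacuum metric on $[\tau_0,\infty)\times\{y\in\R^3:|y|<1\}$,
holomorphic in $y$ on the unit polydisc, whose state $X$ at $\tau_0$ and frame $F_i$ satisfy
\[
\|X\|_1=O(k^{-2J-1}),\qquad\textstyle\int_{\tau_0}^\infty\|F_i\|_1\,d\tau=O(k^{-40}).
\]
\end{theorem}

\begin{proof}
\emph{Step 1: The matching equations.}
The unknown is a bounded pair $Y=(Y_0,\fin Y)$.
It determines a state $X_0=k^{-2J-1}Y_0$ at $\tau_0$, and final data $\fin X=k^{-1}\fin Y$.
Set $X_m=T_m(X_{m-1})$. By induction using \eqref{eq:T},
\[
k^{2J+1-2m}X_m=T^0_m\cdots T_1^0Y_0+O(k^{-3/4}).
\]
In particular $X_m=O(k^{-3})$ for $m<J$, so all the maps are defined.
Set $\mathcal T=T_J^0\cdots T_1^0$. By \eqref{eq:two},
\begin{equation}\label{eq:mono}
\ell_{i_{J+1}}(\mathcal TY_0)=\beta\,\p^{\alpha}\ell_{i_1}(Y_0),
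\end{equation}
where $|\alpha|=2J$ and $\beta$ has a nonzero limit.

We want the following expressions to vanish.
On the right, $(\varphi,\pi)$ are the components of $Y_0$, and $p=p(\tau_0)$.
\begin{align*}
k\big(\Psi(\fin X)-X_J\big)&=\fin Y-\mathcal TY_0+\ldots\\
\lambda_{i_{J+1}}(\fin X)&=1+\ell_{i_{J+1}}(\fin Y)+\ldots\\
k^{2J+1}H(X_0)&=\textstyle\sum_i(\bar p-p_i)\pi_i+\ldots\\
k^{2J}M(X_0)(L_j)&=\textstyle\sum_i\big((p_i-p_j)\p_i\varphi_{ij}+(\bar p-p_i)\p_j\varphi_{ii}\big)
+\p_j(\pi_j-\bar\pi)+\ldots
\end{align*}
The dots are $O(k^{-3/4})$.
This follows from Theorem \ref{thm:final}, from \eqref{eq:ell} and \eqref{eq:M},
and from the constraints for the background.
For $H$, note that all coefficients of $N^2R_g$ are $O(\delta^2)$ at $\tau_0$.

Abbreviate these expressions by $\mathcal G(Y)=\mathbf e+\mathcal AY+\mathcal R(Y)$,
where $\mathbf e$ is the constant $1$ in the second line, $\mathcal A$ is the linear part,
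and $\mathcal R$ are the dots.
The map $\mathcal R$ is holomorphic from each fixed ball for $\|\cdot\|_r$ to $\|\cdot\|_{r'}$.
So its Lipschitz constant is also $O(k^{-3/4})$.

\emph{Step 2: Solution to high order.}
The operator $\mathcal A$ has a real linear right inverse $\mathcal A^{-1}$,
uniformly bounded from $\|\cdot\|_r$ to $\|\cdot\|_{r'}$.
To construct it, say $i_1=1$.
Use the first line to eliminate $\fin Y$.
Set all components of $Y_0$ to zero except
$\varphi_{13},\pi_3,\varphi_{33},\varphi_{31},\varphi_{32}$, and determine these in this order.
By \eqref{eq:mono}, the second line prescribes $\p^\alpha\p_2\varphi_{13}$.
The third line prescribes $\pi_3$.
The last line with $j=3$ prescribes $\p_3\varphi_{33}$,
and with $j=1,2$ it prescribes $\p_3\varphi_{3j}$.
Integrate from the coordinate planes.
We divide only by $\beta$, $p_1+p_2$ and $p_3-p_j$, which stay away from zero.

Iterate $Y^{(m+1)}=-\mathcal A^{-1}(\mathbf e+\mathcal R(Y^{(m)}))$,
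starting from $Y^{(0)}=-\mathcal A^{-1}\mathbf e$.
Then $\mathcal G(Y^{(m+1)})=\mathcal R(Y^{(m+1)})-\mathcal R(Y^{(m)})$.
Each step gains $k^{-3/4}$ and loses as little radius as we like.
So for any fixed $E$, finitely many steps give a real $Y$ with
\[
\|Y\|_{3/2}=O(1),\qquad\|\mathcal G(Y)\|_{3/2}=O(k^{-E}).
\]
Call a quantity negligible if it is $O(k^{-E+C})$ with $C$ independent of $E$.
We now change $\fin X$ by negligible amounts so that Theorem \ref{thm:final} b) applies.
Since $\Psi$ is Lipschitz, $\Psi(\fin X)-X_J$ remains negligible.
From here on we label the directions so that $i_{J+1}=1$.

\emph{Step 3: Exact integrability.}
Using the flow of $\fin D_3$ from $y^3=0$, choose holomorphic coordinates $\tilde y=y+O(1/k)$
with $\fin D_3=k\,\p/\p\tilde y^3$.
Then $k\fin\theta^1=v_1(d\tilde y^1+v_2\,d\tilde y^2)$ with $v_1=1+O(1/k)$.
Since $\fin\theta^1\wedge d\fin\theta^1$ is negligible, so is $\p v_2/\p\tilde y^3$.
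Replace $v_2$ by its value at $\tilde y^3=0$.
Now $\fin\theta^1\wedge d\fin\theta^1=0$, and Theorem \ref{thm:final} a) applies.

\emph{Step 4: The asymptotic constraints are negligible.}
By Step 2, $H$ and $M$ are negligible for $X_0$.
Apply Theorem \ref{thm:ck} b) to \eqref{eq:prop} on $[\tau_0,\tau_J]$,
with $V=(H,k^{-10}M)$ and $\mathsf m=O(k^{-9})$.
It shows that they are negligible for $X_J$, and therefore for $\Psi(\fin X)$.
Apply it again, forward from $t=0$, to the solution in Theorem \ref{thm:final} a),
with $V=(H,\rho M)$ and $\mathsf m=O(k\rho)$.
It shows that $H$ and $\rho M$ are negligible, uniformly in $t$.
In particular $\fin H$ is negligible.
By \eqref{eq:prop} and \eqref{eq:asy}, $H'$ is then bounded by $\rho^{16}$ times a negligible constant.
So are $H-\fin H$ and $(M+t\,d\fin H)'=d(\fin H-H)$.
Hence $\fin M=\lim_{t\to\infty}(M+t\,d\fin H)$ is negligible.

\emph{Step 5: Exact asymptotic constraints.}
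We make three negligible changes, none of which affects $\fin\theta^1$.
First replace $\fin p_3$ by $-\fin p_1\fin p_2/(\fin p_1+\fin p_2)$, so that $\fin H=0$.
Second, replace $\fin\theta^3$ by $e^\phi\fin\theta^3$, where
\[
(\fin p_1+\fin p_2)\fin D_3\phi=-\fin M(\fin D_3),\qquad\phi|_{y^3=0}=0 .
\]
By \eqref{eq:scale}, we then have $\fin M(\fin D_3)=0$.
Third, add $\sigma_1\fin\theta^1+\sigma_2\fin\theta^2$ to $\fin\theta^3$.
This leaves $n$ and $\fin D_3$ unchanged. It adds $\fin D_3\otimes\xi$ to $\kappa$,
where $\xi=\sum_{j=1,2}(\fin p_3-\fin p_j)\sigma_j\fin\theta^j$.
By \eqref{eq:M}, it adds to $\fin M(X)$ exactly
\[
\dv\big(\xi(X)\fin D_3\big)-(\Lie_X\xi)(\fin D_3)
=\big(\Lie_{\fin D_3}\xi+(\dv\fin D_3)\,\xi\big)(X).
\]
Solve the linear transport equation $\Lie_{\fin D_3}\xi+(\dv\fin D_3)\xi=-\fin M$
with $\xi=0$ on $y^3=0$.
Since $\fin M(\fin D_3)=0$, the solution has $\xi(\fin D_3)=0$,
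so it comes from negligible $\sigma_1,\sigma_2$. Now $\fin M=0$.

\emph{Step 6: Conclusion.}
Theorem \ref{thm:final} b) gives a Kasner-like vacuum solution for $\tau\ge\tau_J$.
Its state at $\tau_J$ differs negligibly from $X_J$.
For large $E$, we can apply Lemma \ref{lem:rev} $J$ times to extend it to $[\tau_0,\infty)$,
and its state at $\tau_0$ is $X_0+O(k^{-2J-1})$.
The constraints hold on $[\tau_0,\tau_J]$ by \eqref{eq:prop} and Theorem \ref{thm:ck} b).
The bound on $F_i$ follows from Lemma \ref{lem:rev}, \ref{a2} and \eqref{eq:asy}.
\end{proof}

\subsection{Solutions on the sphere}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Sobolev embedding we may work with $H^s$ for large $s$, and we may assume $\eps<1$.
In this proof, exponents $C$ depend only on $s$ and the background.
In particular they do not depend on $J$, which is chosen at the end.

\emph{Packing.}
Let the quaternion group $\Gamma\subset S^3$, of order eight, act by left multiplication.
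There are an $\eps'>0$ and, for all large $k$, a $\Gamma$-invariant family of disjoint balls $B_\iota$
with radii in $[2\eps'/k,1/(2k)]$ and total measure at least $1-\eps/2$.
Indeed, take a maximal packing of $S^3/\Gamma$ by balls of radius $1/(2k)$,
then a maximal packing of the rest by much smaller balls, and so on.
Each round covers a fixed fraction of what is left.
Shrink all balls by the factor $1-\eps/20$ and call the union $\mathcal V$.
Shrink them by this factor once more and call the union $\mathcal U$. Then c) holds.

\emph{Data at $\tau_0$.}
Let $(g,K)$ be the data of the rescaled background at $\tau_0$.
Move the solution in Theorem \ref{thm:local} to each $B_\iota$, by left translation with the center.
Multiply the difference between its data and $(g,K)$ by a radial cutoff,
supported in $B_\iota$ and equal to one on $\mathcal V\cap B_\iota$.
The sum $\psi$ over all balls is $\Gamma$-invariant.
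By \ref{a1} and Cauchy's estimate, $\|\psi\|_{H^{s+2}}=O(k^{-2J+C})$.
The data $(g,K)+\psi$ satisfy the constraints on $\mathcal V$.
By \ref{a1} and \ref{a3}, Theorem \ref{thm:glue} applies if $J$ is large.
It gives smooth vacuum data on $S^3$ that agree with the local solutions on $\mathcal V$
and are $O(k^{-2J+C})$-close to $(g,K)$.

\emph{Early times.}
Undo the rescaling, which costs another factor $k^C$.
By \ref{a1}, the constant $\Lambda$ in Theorem \ref{thm:back} is at most $k^C$.
Fix $J$ so large that this theorem applies and gives $\mathcal E=O(1/k)$.
For large $k$ we obtain a), and the induced data at $\tau=0$ are as close
to those of $\gfour$ as we wish.

\emph{Late times.}
In the local solutions, $N^2g^{-1}=\sum F_i\otimes F_i$.
So by Theorem \ref{thm:local}, a causal curve moves a total distance $O(k^{-40})$ in space.
This is much less than the distance from $\mathcal U$ to $\p\mathcal V$.
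Hence the causal future of $\{\tau_0\}\times\mathcal U$
lies in the domain of dependence of $\{\tau_0\}\times\mathcal V$.
This domain embeds into the maximal development \cite{cg}.
A future directed causal curve from $\{\tau_0\}\times\mathcal U$ cannot leave the image:
it stays in a compact subset while $\tau$ is bounded, and the curvature diverges as $\tau\to\infty$.
This proves b).
\end{proof}

\begin{remark}[Coexistence]
In any chosen $\Gamma$-orbits of balls one can keep the background data instead.
Over these balls the solution is exactly Mixmaster for $\tau\ge\tau_0$.
So oscillatory and Kasner-like regions can occur in any proportion,
up to a remainder of measure $\eps$.
\end{remark}

\section{Discussion and open questions}

Theorem \ref{thm:main} shows that the set of smooth vacuum data
that oscillate at almost every point contains no irrational Mixmaster data in its interior.
This is in contrast to the scalar field case,
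where the expected behavior holds on open sets around homogeneous solutions \cite{frs}.
We list what the theorem leaves undecided.

Our data are special, since they make a function vanish on an open set.
Oscillation almost everywhere may still hold for a dense $G_\delta$ set of data.
We also say nothing about the remainder of measure $\eps$.
So the weaker conjecture in \cite{cgp},
that oscillations occur along some geodesics for an open set of metrics, is not affected.

The smooth topology matters.
A perturbation of size $k^{-2J}$ at wavelength $1/k$ is small in $C^s$,
but not in an analytic norm.

The hypothesis in Definition \ref{def:irr} is used only in Lemma \ref{lem:bg}.
Homogeneity is used more heavily, but \eqref{eq:bkl} is not specific to it.
We therefore suspect that data with an open Kasner-like region are dense
in a whole neighborhood of Mixmaster data. We have not proved this.

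\appendix

\section{Gluing with polynomial bounds}\label{app}

This appendix is independent of Sections \ref{sec:two}--\ref{sec:true}.
It is a version of the gluing of Corvino-Schoen and Chru\'sciel-Delay \cite{cs,cd}
in which all constants are powers of $k$.
The use of Bogovskii operators follows \cite{mot},
and the passage from a finite type adjoint to a right inverse is related to \cite{imot}.
The constraint map is
\[
\Phi(g,K)=\big(R_g+(\tr K)^2-|K|^2,\;\dv_gK-d\tr K\big).
\]
As above, $\Gamma$ is the quaternion group, acting by left multiplication.
It serves to remove the obstruction that comes from the Killing fields.

\begin{theorem}[Gluing]\label{thm:glue}
Given $s\ge3$, $B>0$, and a Kasner triple $q_*$ with distinct entries,
there is a $C$ such that the following holds for every $\eps'>0$ and all large $k$. Suppose:
\begin{enumerate}[({b}1),leftmargin=12mm]
\item $(g,K)$ are the data of a solution \eqref{eq:ix},
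with $a_i^{\pm1},\bar p^{\,\pm1}\le k^B$ and $|q-q_*|+|\nu|\le1/C$.
\item $\mathcal V$ is a $\Gamma$-invariant union of open balls,
with radii in $[\eps'/k,1/k]$ and mutual distances at least $\eps'/k$.
\item $\psi$ is smooth and $\Gamma$-invariant, $\|\psi\|_{H^{s+2}}\le k^{-C}$,
and $\Phi((g,K)+\psi)=0$ on $\mathcal V$.
\end{enumerate}
Then there is a smooth $\tilde\psi$ that vanishes on $\mathcal V$, with
$\Phi((g,K)+\psi+\tilde\psi)=0$ and
$\|\tilde\psi\|_{H^{s+2}\times H^{s+1}}\le k^C\|\psi\|_{H^{s+2}}$.
\end{theorem}

\begin{proof}
Let $\mathcal O=S^3\setminus\mathcal V$, and let $\Phi'$ be the linearization of $\Phi$ at $(g,K)$.
A quantity is tame if for large $k$ it is at most $k^C$,
where $C$ depends only on $B$, $q_*$ and Sobolev indices.
An operator is admissible of order $d$ if it is pseudodifferential of order $d$,
has tame norms $H^{\sigma+d}\to H^\sigma$,
and preserves the property of being supported in $\mathcal O$.
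Differential operators with tame coefficients are admissible.
So are compositions and $\Gamma$-averages of admissible operators.

\emph{Step 1: The divergence.}
We use the following result of Costabel and McIntosh \cite{cm}.
Let a bounded domain in $\R^3$ be star-shaped with respect to a ball,
and let $\phi$ be smooth, supported in that ball, with integral one.
Then Bogovskii's operator $T$, which depends only on $\phi$, is pseudodifferential of order $-1$.
It preserves supports in the closure of the domain, and $\dv Tv=v-\phi\int v$.

Cover $\mathcal O$ by $O(k^3)$ balls centered in $\mathcal O$,
whose radius is a small multiple of $\eps'/k$.
In normal coordinates, their intersections with $\mathcal O$ are star-shaped
with respect to balls of comparable radius.
Let $T_\iota,\phi_\iota$ be as above, transferred to the volume form $\mu$ and cut off outside the chart.
Let $\chi_\iota$ be a subordinate partition of unity on $\mathcal O$.
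After scaling by $k$, all these objects have uniform bounds.
Moving bump functions along paths in $\mathcal O$ gives tame vector fields $V_\iota$,
supported in $\mathcal O$, with $\dv V_\iota=\phi_\iota-\phi_1$. Then
\[
\mathcal Bv=\textstyle\sum_\iota\big(T_\iota(\chi_\iota v)+V_\iota\int\chi_\iota v\,\mu\big)
\]
is admissible of order $-1$, and $\dv\mathcal Bv=v-\phi_1\int v\,\mu$
for $v$ supported in $\mathcal O$.
Let $\mathcal B^i$ be its components in the frame $L_i$.

\emph{Step 2: A parametrix.}
In this step we sum over repeated indices.
Parametrize a variation $(\dot g,\dot K)$ by the contravariant components
$h^{ij}$ of $\dot g-g\tr\dot g$ and $\varpi^{ij}$ of $\dot K-g\tr\dot K$.
Then $\Phi'=(L_iL_jh^{ij},L_j\varpi^{ij})$,
up to terms of order one in $h$ and order zero in $\varpi$, with tame coefficients.
For a right hand side $v=(v^0,v^i)$, define $\mathcal S_1v$ by
\[
h^{ij}=\mathcal B^{(i}\mathcal B^{j)}v^0,\qquad
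\varpi^{ij}=L_l(Z^{ijl}+Z^{jil}-Z^{lij}),\qquad
Z^{ijl}=\mathcal B^{(j}\mathcal B^{l)}v^i .
\]
The last two terms of $\varpi^{ij}$ contribute only commutators $[L_j,L_l]$ to $L_j\varpi^{ij}$.
So $\mathcal S_1$ is admissible of orders $(-2,-1)$,
and $\Phi'\mathcal S_1=1-\mathcal R$ on $v$ supported in $\mathcal O$,
with $\mathcal R$ admissible of order $-1$.
After averaging, $\mathcal S_1$ and $\mathcal R$ commute with $\Gamma$.

\emph{Step 3: A right inverse that loses derivatives.}
The adjoint $\Phi'^*$ acts on pairs $\xi=(\eta,Y)$ of a function and a vector field.
Up to lower order terms, and up to invertible algebraic maps,
its $g$-component is $\nabla^2\eta$ and its $K$-component is $\Lie_Yg$.
So all second derivatives of $\xi$ are determined by the $1$-jet of $\xi$,
the $g$-component, and the $1$-jet of the $K$-component.
By Moncrief \cite{mo}, solutions of $\Phi'^*\xi=0$ correspond to Killing fields of the development.

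Rescale to mean curvature one, and express jets by ordered monomials in the orthonormal frame.
Consider the linear map that sends the $(m+1)$-jet of $\xi$ at a point $x$ to
\begin{equation}\label{eq:jet}
\big(\,Y(x),\;\;\text{$(m-1)$-jet of the $g$-component},\;\;\text{$m$-jet of the $K$-component}\,\big).
\end{equation}
Its matrix is independent of $x$ and polynomial in $(q,\nu)$.
We claim that it is injective at $(q_*,0)$ for some $m$.
An element of the kernel is determined by its $1$-jet.
So the kernels form a decreasing sequence of subspaces of the space of $1$-jets, which stabilizes.
A stable element is a formal solution of a system with constant coefficients
that expresses all second derivatives by lower ones, so it converges.
It gives a Killing field of the Kasner spacetime with exponents $q_*$.
Such a field preserves the nonconstant Kretschmann scalar,
hence the slices and their three distinct principal directions.
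So it is a translation, and it vanishes because $Y(x)=0$. This proves the claim.

Injectivity is an open condition, so \eqref{eq:jet} has a bounded left inverse under (b1).
Write $Y=\sum_aY^aX_a$ in a basis $X_a$ of right-invariant fields.
These are Killing fields, so $\Phi'^*(0,X_a)=0$.
Apply the left inverse at $x$ to $\xi-(0,\sum_aY^a(x)X_a)$.
This gives differential operators $\mathcal P_0,\mathcal P_a$ with tame coefficients such that
\[
\eta=\mathcal P_0\Phi'^*\xi,\qquad dY^a=\mathcal P_a\Phi'^*\xi\qquad\text{for all $\xi$}.
\]
Let $v$, consisting of a function $v^0$ and a one-form $\hat v$,
be $\Gamma$-invariant and supported in $\mathcal O$.
The group $\Gamma$ acts on the span of the $X_a$ by the adjoint representation,
which has no fixed vector. So $\int\hat v(X_a)\mu=0$. Set
\[
\mathcal S_2v=\mathcal P_0^*v^0-\textstyle\sum_a\mathcal P_a^*\,\mathcal B\big(\hat v(X_a)\big).
\]
Integration by parts gives $\langle\mathcal S_2v,\Phi'^*\xi\rangle=\langle v,\xi\rangle$ for all $\xi$.
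That is, $\Phi'\mathcal S_2v=v$.
Average $\mathcal S_2$ over $\Gamma$. It is admissible of some order $d\ge0$ that depends only on $q_*$.

\emph{Step 4: The nonlinear equation.}
The operator
\[
\mathcal S=\mathcal S_1(1+\mathcal R+\ldots+\mathcal R^{d+1})+\mathcal S_2\mathcal R^{d+2}
\]
is admissible of orders $(-2,-1)$.
It satisfies $\Phi'\mathcal Sv=v$ on the closed subspace of $H^s$
of invariant $v$ supported in $\mathcal O$.
With $\tilde\psi=\mathcal Sv$, the constraints become
\[
v=-\Phi((g,K)+\psi)-\mathcal N(v),\qquad
\mathcal N(v)=\Phi((g,K)+\psi+\mathcal Sv)-\Phi((g,K)+\psi)-\Phi'\mathcal Sv .
\]
Since $\Phi$ is local and equivariant, the right hand side stays in this subspace.
If $\psi$ and $v$ are smaller than a suitable power of $1/k$,
the Lipschitz constant of $\mathcal N$ is a tame multiple of $\|\psi\|_{H^{s+2}}+\|v\|_{H^s}$.
The contraction principle gives a solution with the stated bound.

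\emph{Step 5: Smoothness.}
Suppose $v\in H^\sigma$ for an integer $\sigma\ge s$.
Since $\Phi$ is quasilinear, $\mathcal N(v)=\mathcal M\mathcal Qv$ modulo $H^{\sigma+1}$.
Here $\mathcal Q$ is the operator of order zero that collects the highest derivatives of $\mathcal Sv$.
The matrix $\mathcal M\in H^{\sigma+2}$ is a smooth function of the metric perturbation
that vanishes when the perturbation does.
By (b3), with $C$ large, the $L^2$ operator norm of $\mathcal M\mathcal Q$ is less than $\frac12$.
We have $(1+\mathcal M\mathcal Q)v\in H^{\sigma+1}$.
Apply $\sigma+1$ derivatives and a Friedrichs mollifier.
The commutator with $\mathcal M\mathcal Q$ is bounded from $H^\sigma$ to $L^2$,
uniformly in the mollifier. Hence $v\in H^{\sigma+1}$, and by induction $v$ is smooth.
\end{proof}

\end{document}
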